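\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{The formation of BGK waves from the two-stream instability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations have long indicated that an unstable homogeneous plasma relaxes to a BGK wave. We prove this for a family of two-stream equilibria of the 1D Vlasov-Poisson system with two species and a large mass ratio. The equilibria are flat near zero velocity, and the perturbations are Gevrey, reflection symmetric and zero on the flat part. A generic small perturbation grows, saturates at an amplitude essentially independent of its size, and converges as $t\to\infty$ to a nontrivial BGK wave. We also obtain a heteroclinic orbit from the unstable equilibrium to a BGK wave.
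\end{abstract}

\section{Introduction}

A collisionless plasma of ions $(+)$ and electrons $(-)$ with masses $M_\pm$ is governed in one dimension by the Vlasov-Poisson (VP) system
\begin{equation}\label{vp}
\partial_tf_\pm+v\partial_xf_\pm\mp M_\pm^{-1}\phi_x\partial_vf_\pm=0,\qquad
-\phi_{xx}=\int(f_+-f_-)\,dv .
\end{equation}
Here $x\in\mathbf T=\mathbf R/2\pi\mathbf Z$, and potentials have zero mean. A BGK wave \cite{bgk} is a steady solution with a nonconstant potential $U(x)$, whose distributions are functions of the energies $\frac12M_\pm v^2\pm U$. These waves are what one sees at the end of an instability. In simulations of two counter-streaming beams \cite{rb,am,ck}, the field grows exponentially, saturates, and appears to settle on a BGK wave. With this motivation, Guo and Lin \cite{gl} constructed the first spectrally stable BGK waves, using profiles which are flat near zero velocity.

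There are rigorous results on the two ends of this process. Nonlinear instability of homogeneous states was proved in \cite{gs}; see \cite{beh} for a recent treatment. These results follow the solution for a logarithmic time, until it leaves a neighborhood of the equilibrium. At the other end, Bian, Grenier, Huang and Pausader \cite{bghp} determined the linear stability of generic small BGK waves, and linear damping near inhomogeneous states was studied in \cite{de,hm,we}. Nonlinear results on long time intervals for related models are in \cite{cl,frs}. The theory of nonlinear Landau damping \cite{mv,bmm} covers all times, but its solutions start near a stable homogeneous state and return to one. To our knowledge, no theorem has connected the two ends by identifying the final state of a linear instability of VP.

Two difficulties stand in the way. First, a weak instability normally saturates by trapping the resonant particles, and amplitude expansions are then singular at every order \cite{cr,cj}. Second, convergence to the wave requires control of plasma echoes for all time, around a potential which is not known in advance. We avoid the first difficulty by letting the two species play different roles: the heavy ions drive the instability, and the light electrons saturate it. Most of the paper deals with the second.

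We now define the equilibria. Let $s_0=1.01$. ``Gevrey'' means $|\partial^\alpha g|\le CR^{|\alpha|}\alpha!^{s_0}$. For an even profile $g$ and $\re\lambda>0$ put
\[
Z_g(\lambda)=\int\frac{vg'(v)}{\lambda^2+v^2}\,dv,
\]
extended by continuity to $\re\lambda=0$. Fix an even, compactly supported Gevrey profile $\mu_0\ge0$ at the threshold of the two-stream instability:
\begin{equation}\label{marg}
\begin{gathered}
Z_{\mu_0}(0)=1,\qquad b:=\pi\mu_0''(0)>0,\\
Z_{\mu_0}(\lambda)\ne l^2\quad\text{for }\re\lambda\ge0,\ l=1,2,\dots,\ (\lambda,l)\ne(0,1).
\end{gathered}
\end{equation}
A truncation of the classical profile $v^2e^{-v^2/2}$ is an example (Section 6). Fix even Gevrey functions $\nu\ge0$ and $0\le\vartheta\le1$, both monotone in $|v|$ and constant on $|v|\le1$ and on $|v|\ge2$, with $\int\nu=1$, $\vartheta(0)=0$ and $\vartheta(2)=1$. Let $c_1=-\int\nu'/v>0$ and $c_3=-\frac12\int\nu'/v^5>0$. Given small numbers $w,a,\chi,\delta$ and large numbers $H,V$, set
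\[
\gamma=\frac{\chi c_3a^2}{4b},\qquad \kappa_0=1+\chi c_1+\gamma b,\qquad M_+=\delta^{-1},\qquad M_-=V^{-2},
\]
\begin{equation}\label{eq}
\begin{aligned}
\mu_+(v)&=\frac{\kappa_0}{\delta\gamma}\Big[\mu_0(0)+\big(\mu_0(\gamma v)-\mu_0(0)\big)\vartheta\Big(\frac vw\Big)\Big],\\
\mu_-(v)&=\frac\chi V\,\nu\Big(\frac vV\Big)+\frac{n_h}{HV}\,\nu\Big(\frac v{HV}\Big),\qquad n_h=\int\mu_+\,dv-\chi .
\end{aligned}
\end{equation}
The ions are a rescaled, slightly unstable copy of $\mu_0$, flattened on $|v|\le w$. The electrons are monotone, with a cold and a hot component. The unit of time is chosen so that the growth rate is close to $1$.

Let $\mathcal V_K$ be the space of pairs $h=(h_+,h_-)$ with
\begin{gather*}
h_\pm(-x,-v)=h_\pm(x,v),\qquad\iint(h_+-h_-)=0,\\
\operatorname{supp}h_+\subset\{w\le|v|\le K\},\qquad\operatorname{supp}h_-\subset\{V\le|v|\le K\},
\end{gather*}
and finite norm $\|h\|=\sup_\alpha\|\partial^\alpha h\|_\infty K^{-|\alpha|}\alpha!^{-s_0}$. Finally, let $\jb t=(1+t^2)^{1/2}$, and let
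\[
A_0(t)=(1+e^{-2t})^{-1/2}
\]
be the solution of $A_0'=A_0-A_0^3$ which goes from $0$ to $1$.

\begin{theorem}\label{main}
Assume (\ref{marg}), and let $N\ge1$ and $0<r<\frac12$. There are $w,a,\chi,\delta,H$ such that the following holds for all large $V$, that is, for all large mass ratios.

(i) The equilibrium $\mu=(\mu_+,\mu_-)$ is linearly unstable. It has exactly one growth rate $\lambda_*$ with $\re\lambda_*\ge\frac12$. This rate is real and $|\lambda_*-1|\le r$.

(ii) For all $K,\kappa>0$ there are $\varepsilon_0,C>0$ with the following property. Let $h\in\mathcal V_K$ satisfy
\begin{equation}\label{cone}
0<\|h\|\le\varepsilon_0,\qquad|\mathfrak p(h)|\ge\kappa\|h\|,\qquad
\mathfrak p(h):=\iint\frac{(h_+-h_-)e^{-ix}}{\lambda_*+iv}\,dxdv .
\end{equation}
Then the solution of (\ref{vp}) with data $\mu+h$ converges to a BGK wave $(f^\infty_\pm,U)$ of minimal period $2\pi$. More precisely, $f_\pm(t)\rightharpoonup f_\pm^\infty$ as $t\to\infty$, and for some $T_0=\lambda_*^{-1}\log(1/\|h\|)+O(1)$ and one choice of sign,
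\begin{align*}
\|\phi(t)\mp aA_0(t-T_0)\cos x\|_{C^1}&\le ra&&\text{for }t\ge0,\\
\|\phi(t)-U\|_{C^1}&\le C\jb{t-T_0}^{-N}&&\text{for }t\ge T_0 .
\end{align*}
\end{theorem}

The number $\mathfrak p(h)$ is the component of $h$ on the growing mode. So the theorem applies to $\varepsilon h$ for every $h$ outside a hyperplane of $\mathcal V_K$ and all small $\varepsilon>0$. The final amplitude $a$ does not tend to zero with $\varepsilon$. The limit $\varepsilon=0$ corresponds to the next result.

\begin{theorem}\label{het}
For the equilibria of Theorem \ref{main} there is a solution of (\ref{vp}), defined for all $t\in\mathbf R$, which converges uniformly and exponentially to $\mu$ as $t\to-\infty$, and converges to a BGK wave as $t\to+\infty$ in the sense of Theorem \ref{main}.
\end{theorem}

These theorems concern a particular regime. The saturation is of Landau type, as in the formal theory of \cite{sr}, and is not caused by trapping. We do not treat saturation by trapping, perturbations inside the flat part, or perturbations without the reflection symmetry.

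Last, we describe the proof. The only unknown is the potential on the whole time line, and we find it by the Schauder theorem near $aA_0(t)\cos x$. There are three ingredients. The first is to measure regularity in time only, in a variable $\tau$ which behaves like $t^{0.02}$ for large $t$. This norm does not depend on the final potential. The second is to follow particles at complex times, with $x$ as the evolution variable. A suitable velocity contour sends them toward the real axis, which cuts off the memory of the plasma. The third is to split the distribution into a slow and an oscillating part. The slow part gives the linear response of the ions and the adiabatic response of the electrons. The oscillating part carries the echoes and is of lower order. All estimates are uniform in the speed of the particles.

The flatness assumption and the use of action-angle variables come from \cite{gl}. The idea of paying for echoes by a gradual loss of Gevrey regularity comes from \cite{mv,bmm}. We also use almost analytic extensions \cite{dy} and the classical adiabatic invariance of the action \cite{ar}.

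\section{Decomposition in Time}

We may assume that $N$ is larger than an absolute constant. Let
\[
\ell(t)=\jb t-t+10^{-2}\jb t^{0.98},\qquad\tau(t)=\int_0^t\frac{dt'}{\ell(t')} .
\]
We regard functions of $t$ also as functions of $\tau$. The inverse $t(\tau)$ is holomorphic in a strip, and there $\im\tau=\im t/\ell(\re t)+O(|\im\tau|^2)$. In estimates and inequalities, a complex $t$ stands for its real part.

\begin{lemma}\label{focus}
There is a smooth $\varkappa(t)\ge0$, equal to $0$ for $t\le1$ and to $1/t$ for $t\ge2$, such that for all $t'\le t$
\[
\ell(t)\,|1-\varkappa(t)(t-t')|\le\ell(t')\big(1-c\min\{1,(t-t')/\jb t\}\big).
\]
\end{lemma}

\begin{proof}
For $t\le2$ we have $\ell'/\ell\le-1/(2\jb t)$, so $\varkappa=0$ works there. For $t\ge1$, $\varkappa=1/t$ works. Indeed $t\ell'/\ell\le0.98$ on $t>0$, which handles $t'>0$. For $t'\le0$ use $\ell(t)/t\le\ell(1)<1$ and $\ell(t')\ge2|t'|$. The inequality is convex in $\varkappa$, so we can interpolate on $[1,2]$.
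\end{proof}

Put $s=2.03$, $m_n=n^s$ and $y_n=n^{1-s}$, so that $m_ny_n=n$. For bounded $u$, let $u_{\le n}$ be the convolution in $\tau$ with $K_n(\tau)=\sin(m_n\tau)e^{-\tau^2/y_n^2}/(\pi\tau)$. For $n\ge2$ we have $K_n-K_{n-1}=\sum_\pm e^{\pm im_n\tau}K_n^\pm$, where
\[
K_n^\pm(\tau)=\pm\frac{e^{-\tau^2/y_n^2}-e^{\mp i(m_n-m_{n-1})\tau}e^{-\tau^2/y_{n-1}^2}}{2\pi i\tau}.
\]
These kernels are entire, and $|K_n^\pm|\lesssim y_n^{-1}e^{-c|\tau|^2/y_n^2}$ for $|\im\tau|\le10y_n$. Thus
\[
\Delta_nu:=u_{\le n}-u_{\le n-1}=\sum_\pm\Delta_n^\pm u,\qquad
\Delta^\pm_nu=e^{\pm im_n\tau}u_n^\pm,
\]
with $u_n^\pm=K_n^\pm*(e^{\mp im_n\tau}u)$. Define
\begin{gather*}
[u]_n(\tau)=e^n\max_\pm\sup_{|y|\le2y_n}|u_n^\pm(\tau+iy)|,\qquad|u|_G=\sup|u|+\sup_{n,\tau}[u]_n(\tau),\\
|u|_\theta=\sup_{t\le0}e^{-\theta t}|u|+\sup_{t\ge0}\big(|u|+\jb{wt}^N|u-u(\infty)|\big).
\end{gather*}
Let $X_\theta$ have the norm $|u|_G+|u|_\theta$, and put $X=X_{0.9}$, $Y=X_{1.5}$. For a potential $\phi(t,x)$, the norm $\|\phi\|_X$ is the Lipschitz constant of $x\mapsto\phi(\cdot,x)\in X$, and similarly for $Y$. Balls in these spaces are compact for uniform convergence.

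We note three direct consequences of the definitions. First, $[u]_n\lesssim e^n\sup|u|$, so only large $n$ need attention. Second, $u_{\le k}$ is bounded by $C|u|_G$ on $|\im\tau|\le\frac45y_k$. Third, the Gaussian decay of the kernels and a contour shift for the constant $u(\infty)$ give
\begin{equation}\label{range}
[u]_n(\tau(t))\le C_we^{-n}|u|_{0.8}\qquad\text{unless}\quad-30n\le t\le e^{2n/N}.
\end{equation}

The next lemma is how we bound $[u]_n$.

\begin{lemma}\label{atoms}
Let $n$ be large, $k_0=\lfloor n/2\rfloor$, $\tau_0\in\mathbf R$, and
$Q_k=\{|\re\tau-\tau_0|\le1,\ |\im\tau|\le\frac34y_k\}$. Suppose that $u=\sum_{k\ge k_0}v_k$, and that $v_k$ has a $C^1$ extension to $Q_k$ such that:

1) $|v_k|\le Be^{n/4-(k-k_0)/20+C|\tau-\tau_0|}$ on $\mathbf R\cup Q_k$, and $|\bar\partial v_k|\le Be^{-3k}$ on $Q_k$;

2) for $k>k_0$, $|v_k|\le B_ke^{-k+m_k|\im\tau|}$ on the part of $Q_k$ where $|\im\tau|\ge y_k/10$.

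Then $[u]_n(\tau_0)\lesssim Be^{-n/5}+\sum_{k>k_0}B_ke^{-|k-n|/10}$.
\end{lemma}

\begin{proof}
In the integral defining $(v_k)_n^\pm$, move the segment $|\tau-\tau_0|\le1$ to $\im\tau=\mp y$ by Stokes' formula. The vertical sides and the rest of the real line carry a factor $e^{-c/y_n^2}$. The area terms contribute $O(Be^{n-3k_0})$ in total.

For $k=k_0$ take $y=\frac32y_n$, which gives $Be^{n+n/4-3n/2}$. For $k_0<k\le n$ take $y=\frac34y_n$. Since $(m_n-m_k)y_n\ge\frac32(n-k)$, this gives $B_ke^{-(n-k)/8}$. For $k>n$ take $y=y_k/10$. Since $(m_k-m_n)y_k\le s(k-n)$, this gives $B_ke^{-(k-n)/2}$.
\end{proof}

Let $\mathcal S$ be the class of bounded holomorphic functions on $\re\lambda>0$ which have Gevrey boundary values, and which are holomorphic and zero at $\lambda=\infty$. It contains $Z_g$ for compactly supported even Gevrey $g$. It is closed under products, under $G\mapsto(G-G(0))/\lambda$, and under $G\mapsto(1+G)^{-1}-1$ if $1+G$ has no zero in $\re\lambda\ge0$. We write $G(\partial_t)$ for the causal convolution with Laplace symbol $G$.

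\begin{lemma}\label{ops}
The following bounds are uniform in $0<w<1$.

(i) $\|uv\|_Y\lesssim\|u\|_X\|v\|_X$.

(ii) If $|\partial_\tau^ju|\le BR^jj!^{2s_0}$ for all $j$, then $|u|_G\le C_RB$. This applies if $|\partial_t^ju|\le BR^jj!^{s_0}\exp(-c|t|^{1/s_0})$.

(iii) For $G\in\mathcal S$ and $\Lambda\ge w/2$, $G(\partial_t/\Lambda)$ is bounded on $X$ and $Y$, uniformly in $\Lambda$.

(iv) $[(\partial_t+2)^{-1}u]_n\lesssim\sup_{k,\tau}\dfrac{[u]_k}{1+m_k/\ell}+e^{-cn}|u|_G$.

(v) The operator $\partial_t-1+3A_0^2$ has a bounded causal inverse $\mathcal G$ on $Y$.
\end{lemma}

\begin{proof}
The bounds on $|\cdot|_\theta$ are elementary, so we only apply Lemma \ref{atoms}. For (i), take $v_{k_0}=u_{\le k_0}v_{\le k_0}$ and $v_k=u_{\le k}v_{\le k}-u_{\le k-1}v_{\le k-1}$. For (ii), take $v_{k_0}=u$, extended by its Taylor polynomial of order $n$ in $\im\tau$. Then $|\bar\partial u|\lesssim B(Cn^{-0.01})^n$.

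For the linear operators, $v_{k_0}$ is the image of $u_{\le k_0}$ and $v_k$ is the image of $\Delta_ku$.

(iii) By Plancherel's theorem the kernel $\check G$ satisfies
\[
\int_0^\infty\jb t^N|(t\partial_t)^j\check G|\,dt\le CR^jj!^{s_0}.
\]
Without the weight, this bound is invariant under dilation. Extend the kernel by its Taylor polynomial of order $k$ in $\log t$. For complex $t$, integrate over the ray $t-z(1+i\varkappa\im t)$, $z>0$. By Lemma \ref{focus}, $|\im\tau|$ exceeds its initial value on this ray by at most $O(y_k^2)$, and $m_ky_k^2\le1$. This gives 2). The $\bar\partial$ error is $O((Ck^{s_0-s})^k)$.

(iv) For $\psi=\Delta_k^\pm u$ put $\psi^\sharp(\tau)=\int_{\tau\pm iy_k}^\tau\psi$. If $|\psi|\le S$ is the bound on $\psi$ furnished by $[u]_k$, then
\begin{equation}\label{anti}
|\psi^\sharp|\lesssim S/m_k,\qquad\psi=\partial_\tau\psi^\sharp+O(e^{-k}S).
\end{equation}
Compute $\int^te^{-2(t-t')}\psi(t')dt'$ along the line $\im\tau=\mathrm{const}$. Estimating directly, or after one integration by parts, we gain $\min\{1,\ell/m_k\}$.

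(v) We have $\mathcal Gu=A_0'(t)\int_{-\infty}^tu/A_0'$, where $A_0'=e^{-2t}A_0^3$ is holomorphic in a $\tau$-strip. Write this as a multiple of $A_0'$, which is covered by (ii), plus $A_0'(t)\int_0^tu/A_0'$. In the last integral go from $0$ to $i\im\tau$ and then horizontally. The kernel is $O(e^{-c|t-t'|})$ on this path, which gives 2).
\end{proof}

\section{Action-Angle Variables at Complex Times}

We now consider one population of particles, of speed $V\ge w/2$, in a given real potential $W$ with $\|W\|_X=\eta\le\eta_0$:
\begin{equation}\label{pop}
f_t+V(vf_x-W_xf_v)=0,\qquad f(t,x+Vvt,v)\to g(x,v)\quad(t\to-\infty).
\end{equation}
We assume that $g$ is constant for $|v|\le1$ and zero for $|v|\ge4$, and that
\begin{equation}\label{gclass}
|\partial_x^i\partial_v^jg|\le R_0^{i+j}\,i!^{s_0}j!^{s_0+1}.
\end{equation}
We call $g$ \emph{homogeneous} if it is even and independent of $x$. Otherwise we require $g=0$ for $|v|\le1$. In Sections 3 and 4, $\eta_0$ depends only on $w$ and $N$. Other constants may also depend on $R_0$, but \emph{they do not depend on $V$ if $g$ is homogeneous}. We treat $v>0$; the other half follows by reflection. Averages over $x$ are denoted by $\jb\cdot_x$.

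Put $e=\frac12v^2+W$, $p=\sqrt{2(e-W)}$ and $P=1/p$. In the variables $(t,x,e)$, the equation and the density are
\begin{equation}\label{xe}
Vf_x+Pf_t+PW_tf_e=0,\qquad\rho[W]=-\int pf_e\,de .
\end{equation}
The backward characteristic from $(t,x,e)$ has position $x-Vz$, time $T(z)$ and energy $E(z)$, where
\[
T_z=-P,\qquad E_z=-PW_t .
\]
The value of $f$ is $g(x_-,v_-)$, where $(x_-,v_-)$ are the incoming coordinates of this characteristic. Since $|W_t|$ is integrable and small, $f$ is constant near and inside the trapped region, and only energies with $P\approx1$ matter.

We also use as backgrounds the truncations
\begin{equation}\label{trunc}
W_{\le k-1}+\theta\Delta_kW\quad\text{and}\quad\theta W_{\le k},\qquad0\le\theta\le1,
\end{equation}
on the strip $|\im\tau|\le\frac45y_k$. In this section $W$ denotes any of these backgrounds, and $U(x)$ is its limit at $t=+\infty$. Let $U_*=U$ in the region $t\ge-1$ and $U_*=0$ in the region $t\le1$; in the overlap either choice is allowed. The amplitudes $(W-U_*)_n^\pm$ are $O(\eta\min\{e^{-n},\jb t^{-N}\})$. Summing over $n$ gives
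\begin{equation}\label{back}
|\partial_\tau^j(W-U_*)|\le C_j\eta\jb t^{-N/6}.
\end{equation}

Let $P_*=(2(e-U_*))^{-1/2}$ and $1/\omega(e)=\jb{P_*}_x$. Let $\beta(x,e)$ have zero mean, with $\beta_x=1-\omega P_*$. The angle
\[
\Theta=\omega(E)T+z+V^{-1}\beta(x-Vz,E)
\]
is conserved by the stationary flow, and in general
\begin{equation}\label{angle}
\Theta_z=-\omega(P-P_*)+(\omega'T+\beta_e/V)E_z,\qquad E_z=-PW_t .
\end{equation}
Orbits of the stationary flow are labeled by $E$ and $x-V\Theta$ modulo $2\pi$. In particular $x_-=x-V\Theta(\infty)$.

For complex $t$ with $y=\im\tau(t)$ and $|y|\le\frac34y_k$, we take $e$ on the contour
\[
\mathcal C_t:\qquad\frac1{\omega(e)}=\xi\,(1+i\varkappa(\re t)\im t),\qquad\tfrac15\le\xi\le\tfrac65 ,
\]
where $\omega$ is formed with $U$. For $\re t\ge2$, this contour depends only on $\arg t$, and $\theta=\omega(e)t$ is real on it.

\begin{lemma}\label{char}
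Let $\eta_0$ and $c_0$ be small.

(i) For $t\ge1$, $v_--\sqrt{2e}=O(\eta)$ together with its derivatives in $(\theta,e)$ up to order $2N$, and these derivatives of $x_-/V$ are bounded. For $t\le1$, $v_--\sqrt{2e}=O(\eta\jb t^{-20})$ together with five derivatives in $(t,e)$. The first derivatives of $T$ and $E$ in $(t,e)$ are $O(\jb t\jb T)$.

(ii) For $0\le z\le c_0\jb t$, and also for all $z<0$ if $t\ge1$ and $t,e$ are real,
\[
(\Theta,E)(z)-(\Theta,E)(0)=O\big(\eta\min\{|z|,\jb t\}\jb t^{-N/10}\big).
\]
The same holds after applying $\partial_e$ and $\jb t\partial_t$ up to $2N$ times. In particular, for $0\le z\le c_0\jb t$,
\begin{equation}\label{twist}
\partial_\xi^jT=O(z)\quad(1\le j\le2N),\qquad\partial_z\partial_\xi T=-1+O(\eta+|y|).
\end{equation}

(iii) For $e\in\mathcal C_t$ and all $z\ge0$,
\[
|\im\tau(T)|\le|y|\big(1-c\min\{1,z/\jb t\}\big)+O(y^2).
\]
Moreover $\im v_-=O(y)$ and $\im x_-=O(Vy\jb{\min\{t,0\}})$.

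(iv) Let $J(t,e)=\jb p_x$ be the action. There is $Q=O(\|W_t\|_\infty)$ such that along characteristics
\[
\frac d{dz}\Big(J+\frac QV\Big)=O\Big(\frac{\|W_{tt}\|_\infty+\|W_t\|_\infty^2}V\Big).
\]
In particular $v_-=J(t,e)+O(\eta/V)$.
\end{lemma}

\begin{proof}
Regard the right sides of (\ref{angle}) as functions of $(\Theta,E)$. We have $\partial_\Theta T=O(1)$ and $\partial_ET=O(\jb T)$, and by (\ref{back}) each derivative $\jb T\partial_T$ costs at most $\jb T^{0.02}$. So their derivatives $\partial_\Theta^i\partial_E^j$ are $O(\eta\jb T^{-N/10-i})$ for $i+j\le2N$. These bounds are integrable in $z$, and the variational equations give (ii). They also give (i) if we switch from $U_*=U$ to $U_*=0$ at a fixed $z$ with $|T|\le1$, since this change of variables has bounded derivatives.

(iii) Let $\alpha=|\im t|/\jb t\approx|y|\ell(t)/\jb t$, and assume as a bootstrap that $|\im T|\le C\alpha\jb T$. All the functions involved are real for real arguments. So their imaginary parts are bounded by their first derivatives times the imaginary parts of the arguments. This gives $\im E=O(\alpha)$.

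Write $T=t-z/\omega(e)-I$, with $I=\int_0^z(P-1/\omega(e))\,dz'$. Where $T\ge0$, the integrand is an $O(\eta)$ periodic function of zero mean plus $O(\eta\jb T^{-2})$. Where $T<0$, it is $O(\eta)$. Hence $|I|\lesssim\eta\min\{z,\jb T\}$, and $\im I$ obeys the same bound times $\alpha$. By the choice of $\mathcal C_t$,
\[
\im T=\im t\,\big(1-\varkappa\re(t-T)\big)+O\big(\alpha\eta\min\{z,\jb T\}\big).
\]
This closes the bootstrap. Divide by $\ell(T)$. Since $\jb T/\ell(T)\lesssim\jb t/\ell(t)$, the error becomes $O(\eta|y|\min\{1,z/\jb t\})$, and Lemma \ref{focus} gives the first claim. The bound on $x_-$ follows by evaluating $\Theta$ where $T\approx\min\{t,0\}$ and integrating (\ref{angle}) from there.

(iv) We have $dJ/dz=P\jb{PW_t}_x-\jb P_xPW_t$, which has zero mean in $x$. Let $Q$ be its antiderivative in $x$ with zero mean. Then $\frac d{dz}(J+Q/V)=-P(Q_t+W_tQ_e)/V$.
\end{proof}

\section{The Density Operator}

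Let $\R_V[g;W]=(-\partial_x^2)^{-1}(\rho[W]-\rho[0])$ be the potential generated by (\ref{pop}), where $(-\partial_x^2)^{-1}$ discards the mean. For homogeneous $g$, its linear part in $W$ acts on the Fourier mode $l\ne0$ as $l^{-2}Z_g(\partial_t/(V|l|))$. We write $\N_V[g;W]$ for $\R_V$ minus this linear part.

The limit $V=\infty$ is the adiabatic response. For a small function $W(x)$, let $p(J;W)=\sqrt{2(e-W)}$, with $e$ chosen so that $\jb p_x=J$. The contribution of $v>0$ to the adiabatic density is
\[
\rho^{ad}[g;W]=-\int_0^\infty g'(J)\,p(J;W)\,dJ .
\]
This defines $\R_\infty$ and $\N_\infty$ at each time. By Lemma \ref{ops}(i) and the implicit function theorem in a Banach algebra, they are analytic near $0$ in $X$, with bounds independent of $w$. Up to terms independent of $x$,
\[
p=-\frac WJ-\frac{W^2}{2J^3}-\frac{W^3-\jb{W^2}_xW}{2J^5}+O(W^4).
\]
Hence, with $c_2=-\frac12\int\nu'/v^3$,
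\begin{equation}\label{cubic}
\N_\infty[\nu;W]=-(-\partial_x^2)^{-1}\big(c_2W^2+c_3(W^3-\jb{W^2}_xW)\big)+O_Y(\|W\|_X^4).
\end{equation}

\begin{proposition}\label{key}
Let $\|W\|_X=\eta\le\eta_0$ and $V\ge w/2$.

(i) If $g$ is homogeneous, then $\|\N_V[g;W]\|_Y\lesssim\eta$, and $\|\N_V[g;W]\|_Y=o(\eta)$ as $\eta\to0$. Both hold uniformly in $V$ and $W$.

(ii) If $g$ is homogeneous, then $\|(\partial_t+2)^{-1}(\N_V-\N_\infty)[g;W]\|_Y\to0$ as $V\to\infty$, uniformly in $W$.

(iii) For every $g$, $\|\R_V[g;W]\|_{X_{0.8}}\le C_V$.

(iv) As $t\to\infty$, $f$ converges weakly, on each side $\pm v>0$, to a function of $\frac12v^2+U$. The density converges uniformly to the density of this limit.
\end{proposition}

The main step is an estimate for the linearized response at complex times. In the next lemma the background $W^\flat$ is one of the truncations (\ref{trunc}), or zero. We write $d\R_V\psi$ for the derivative of $\R_V$ at $W^\flat$ in the direction $\psi$.

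\begin{lemma}\label{line}
Let $k$ be large, $\psi=\Delta_k^\pm W$, $-Ck\le t\le e^{5k/N}$ and $y=\im\tau(t)$. Put
\[
S=\eta e^{-k+m_k|y|},\qquad\sigma=m_k/\ell(t).
\]
The field $\partial_xd\R_V\psi$ has an extension to $|y|\le\frac34y_k$ which is $O(\eta\jb t^Ce^{-k/10})$, with $\bar\partial$-derivative $O(\eta e^{-3k})$. For $|y|\ge y_k/10$ and every $R\ge1$ we have:

(a) it is $O(S)$;

(b) for homogeneous $g$, it differs from its value for $W^\flat=0$ by
\[
O\big(S(R^{-1}+C_R(\eta^{1/2}+k^{-1/30}))\big);
\]

(c) for homogeneous $g$, it differs from $\partial_xd\R_\infty\psi$ by
\[
O\big(S(R^{-1}+C_R(V^{-1/2}+\sigma/V+k^{-1/30}))\big).
\]
\end{lemma}

\begin{proof}
We drop the sign $\flat$. The proof has four steps.

\textit{Step 1. Representation.} With $\{f,g\}=f_eg_t-f_tg_e$, equation (\ref{xe}) reads $Vf_x+\{p,f\}=0$. Let
\[
\Gamma(t,x,e)=\int_0^\infty P\,\psi(T,x-Vz)\,dz,
\]
so that $V\Gamma_x+\{p,\Gamma\}=P\psi$. By the Jacobi identity the variation of $f$ is $\{\Gamma,f\}$. So the variation of the density is
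\begin{equation}\label{drho}
\delta\rho=\int P\big[(\psi-\Gamma_t)f_e+\Gamma_ef_t\big]de=V\int(\Gamma_xf_e-\Gamma_ef_x)\,de .
\end{equation}
The second form follows from the equations for $f$ and $\Gamma$. Also, since $P=-T_z$ and $T_e=0$ at $z=0$, an integration by parts in $z$ gives
\begin{equation}\label{gammae}
\Gamma_e=-V\int_0^\infty T_e\,\psi_x(T,x-Vz)\,dz .
\end{equation}

Extend $g$ by its Taylor polynomial of order $k$ in $(\im x,\im v)$. By (\ref{gclass}) and Lemma \ref{char}(iii), at $(x_-,v_-)$ this extension has bounded derivatives of any fixed order. Its $\bar\partial$-derivatives there are $O(k^C(Ck^{-0.02})^k)$. So we may compute as if $g$ were holomorphic, with errors $O(\eta\jb t^Ce^{-10k})$. We extend $\delta\rho$ by integrating (\ref{drho}) over $\mathcal C_t$. The integrand vanishes near the ends of $\mathcal C_t$, so Stokes' formula gives the bound on $\bar\partial$.

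The amplitude of $\psi$ is $O(\eta\min\{e^{-k},\jb T^{-N}\})$ for $T<0$. Together with Lemma \ref{char}(i), the first form in (\ref{drho}) gives the bound $\eta\jb t^Ce^{-k/10}$. This bound also holds for all real $t$.

From now on $|y|\ge y_k/10$. Put $L=\jb t/k$ and note that $\sigma L\gtrsim k$. By Lemma \ref{char}(iii),
\begin{equation}\label{memory}
|\psi|+|\psi_x|\lesssim Se^{-cz/L}\quad\text{at }(T,x-Vz),\qquad0\le z\le c_0\jb t .
\end{equation}
The range $z\ge c_0\jb t$ contributes $O(S\jb t^Ce^{-ck+10k/N})$ to $\Gamma$, to $\Gamma_t$ and to $\Gamma_e/V$. Here $c$ and $C$ do not depend on $N$. Since $t\le e^{5k/N}$ and $N$ is large, such terms are $O(Se^{-ck/2})$, and we discard them.

\textit{Step 2. Slow and oscillating parts.} Let $t_1=C/w$ with $C$ large. For $t\le t_1$, put $f^{sl}=f$, $f^{osc}=0$ if $g$ is homogeneous, and $f^{sl}=0$, $f^{osc}=f$ otherwise. For $t>t_1$, regard $f$ as a function of $(x,\theta,e)$. Let $\mathcal M$ be the average over $[\theta-2\pi/V,\theta]$, and put
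\[
f^{osc}=(1-\mathcal M)^{200}f,\qquad f^{sl}=f-f^{osc}.
\]
These shifts move $t$ along its ray toward the origin, so they stay in the domain. Now $1-\mathcal M$ is $V^{-1}\partial_\theta$ composed with convolution by a bounded measure. Hence
\begin{equation}\label{osc}
f^{osc}=V^{-200}\partial_\theta^{200}f^\sharp ,
\end{equation}
where $f^\sharp$ has bounded derivatives in $(\theta,e)$ by Lemma \ref{char}(i). If $g$ is homogeneous we first subtract $g(\sqrt{2e})$ from $f$, so that $f^\sharp$ vanishes near the ends of $\mathcal C_t$.

By Lemma \ref{char}(ii), the flow over one spatial period maps $(\theta,e)$ to $(\theta-2\pi/V,e)+O(t^{-20}/V)$. As $f$ is conserved, $\partial_\theta\mathcal Mf=O(t^{-20})$. By (\ref{xe}), $Vf_x=-\omega P_*f_\theta+O(t^{-20})$, so also $V\partial_x\mathcal Mf=O(t^{-20})$. These bounds hold with five derivatives in $(\theta,e)$. The function $f^{sl}$ is a polynomial in $\mathcal M$ applied to $\mathcal Mf$. Therefore, at fixed $t$,
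\begin{equation}\label{slow}
\partial_e^jf^{sl}=O(1)\quad(j\le4),\qquad V\partial_e^jf_x^{sl}=O(\jb t^{-10})\quad(j\le1).
\end{equation}
For $t\le t_1$, (\ref{slow}) follows directly from Lemma \ref{char}(i) and (\ref{xe}). We insert $f=f^{sl}+f^{osc}$ in the second form in (\ref{drho}).

\textit{Step 3. The oscillating part.} Its density is $-V\partial_x\int\Gamma_ef^{osc}de$. By (\ref{gammae}), its field is, up to sign and mean,
\[
V^2\int f^{osc}I\,de,\qquad I=\int_0^{c_0\jb t}T_e\,\psi_x(T,x-Vz)\,dz .
\]
For homogeneous $g$, the factor $V^2$ is absorbed by (\ref{osc}). We show that this field is $O(Sk^{-1/30})$.

Suppose first that $\jb t\ge k^{16/15}$, so that $t>t_1$. At fixed $t$ we have $\omega't\,\partial_\theta=\frac d{de}-\partial_e$, where $\partial_e$ is taken at fixed $\theta$. By (\ref{twist}) and (\ref{memory}), $\partial_e^jI=O(SL^2(\sigma L)^j)$. Integrating by parts $200$ times in (\ref{osc}), we get the bound $SL^2(\sigma L/t)^{200}$. Since
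\[
\sigma L/t\lesssim k^{1.03}t^{-0.98}\lesssim t^{-0.014},
\]
this is $O(St^{-0.8})$.

Suppose next that $\jb t\le k^{16/15}$. We only use that $f^{osc}$ is bounded, and estimate $\int|I|^2d\xi$ with a smooth cutoff in $\xi$. Write $|I|^2$ as a double integral over $z$ and $z'$. The integrand is $O(S^2zz'e^{-c(z+z')/L})$, and has the complex phase
\[
\Phi=\pm m_k\big(\tau(T(z))-\overline{\tau(T(z'))}\big).
\]
By (\ref{twist}), $|\Phi_\xi|\ge|\re\Phi_\xi|\gtrsim\sigma|z-z'|$ and $|\Phi_{\xi\xi}|\lesssim\sigma(z+z')$. The amplitude $W_k^\pm$ varies on the scale $y_k$ in $\tau$. So a $\xi$-derivative of the amplitudes costs $1+\sigma(z+z')/k$. Where $|z-z'|\ge k^{-1/3}(z+z')$, one integration by parts in $\xi$ gains the factor
\[
k^{-2/3}+\frac{k^{2/3}}{\sigma(z+z')}\lesssim k^{-2/3}+k^{-1/3}\frac L{z+z'} .
\]
The remaining region has relative width $k^{-1/3}$. Hence $\int|I|^2d\xi\lesssim S^2L^4k^{-1/3}$. Since $L\le k^{1/15}$, the field is $O(SL^2k^{-1/6})=O(Sk^{-1/30})$.

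\textit{Step 4. The slow part.} By the equation for $\Gamma$, its density is
\[
\int Pf_e^{sl}(\psi-\Gamma_t)\,de+\int\Gamma\,\partial_e\big(PW_tf_e^{sl}+Vf_x^{sl}\big)de .
\]
Since $|\Gamma|\lesssim SL$, the second term is $O(S/k)$ by (\ref{slow}). In $\Gamma_t$, the term in which $\partial_t$ falls on $P$ is also $O(S/k)$. It remains to estimate
\begin{equation}\label{mainterm}
\int Pf_e^{sl}\,\psi(t,x)\,de-\int_0^{c_0\jb t}\!\!\int Pf_e^{sl}\,\big(PT_t\psi_t\big)(T,x-Vz)\,de\,dz .
\end{equation}
The inner integral is $O(\sigma S)$. By (\ref{anti}), $\psi_\tau=\psi^\sharp_{\tau\tau}$ up to a term that we discard. Moreover $|\partial_e\tau(T)|\approx z/\ell$, and the higher $e$-derivatives of $\tau(T)$ are $O(z/\ell)$. Two integrations by parts in $e$ show that the inner integral is $O(\sigma S(\sigma z)^{-2})$. This proves (a).

It also shows that, with an error $O(S/R)$, we may insert a smooth cutoff $\zeta_0(\sigma z/R)$, where $\zeta_0=1$ near $0$ and $\zeta_0=0$ beyond $1$. For $\sigma z\le R$ the variable $\tau$ changes by $O(R/m_k)$. So we may freeze $W$, $\ell$ and the amplitude of $\psi$ at the time $t$, with an error $O(C_RS/k)$. Let $P^0(x)=(2(e-W(t,x)))^{-1/2}$ and $D(z)=\int_0^zP^0(x-Vz')dz'$. Then (\ref{mainterm}) becomes
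\begin{equation}\label{frozen}
\begin{gathered}
\int P^0f_e^{sl}\,\big(\psi(t,x)-\Lambda\big)\,de,\\
\Lambda=\pm i\sigma\int_0^\infty\zeta_0\Big(\frac{\sigma z}R\Big)e^{\mp i\sigma D(z)}(P^0\psi)(t,x-Vz)\,dz .
\end{gathered}
\end{equation}

For (b), note that $f^{sl}=g(\sqrt{2e})+O(\eta)$. By interpolation with (\ref{slow}), the $e$-derivatives differ by $O(\eta^{1/2})$. The function $P^0$ and the contour are within $O(\eta)$ of those for $W=0$. So (\ref{frozen}) gives (b).

For (c), average the periodic functions of $z$ in $\Lambda$, with an error $O(C_RS\sigma/V)$, and then integrate by parts once in $z$. This gives
\[
\Lambda=\frac{\jb{P^0\psi}_x}{\jb{P^0}_x}+O\big(S/R+C_RS(\sigma/V+1/k)\big).
\]
By Lemma \ref{char}(iv) and interpolation, $f_e^{sl}=\partial_e[g(J(t,e))]+O(V^{-1/2})$. With these substitutions (\ref{frozen}) becomes
\[
\int g'(J)P^0\Big(\psi-\frac{\jb{P^0\psi}_x}{\jb{P^0}_x}\Big)dJ .
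\]
After moving the $J$-contour to the real axis, this is the derivative of $\rho^{ad}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\textit{Step 1. Behavior at $t=\pm\infty$.} All $\tau$-derivatives of $W$ are $O(\eta)$. Interpolation on unit $\tau$-intervals gives $|\partial_t^jW|\lesssim\eta e^{0.85t}$ for $t\le0$, and $|\partial_t^jW|\lesssim\eta\jb t^{-N-0.9j}$ for $t\ge0$, $j=1,2$. Expand the characteristics in $W$. To first order we get $|\partial_x\R_V|\le C_Ve^{0.8t}$ for $t\le0$ and any $g$. For homogeneous $g$, the second order expansion and Lemma \ref{char}(iv) give
\begin{equation}\label{early}
|\partial_x\N_V|\le C_T\eta^2e^{1.6t}\quad(t\le T),\qquad|\partial_x(\R_V-\R_\infty)|\lesssim\eta/V\quad(t\in\mathbf R).
\end{equation}

For $t\ge1$, let $(\Theta_+,e_+)$ be the limit of $(\Theta,E)$ as $z\to-\infty$. By Lemma \ref{char}(i)--(ii), $f=F(x;\Theta_+,e_+)$, where $F$ has $2N$ bounded derivatives in $(\Theta_+,e_+)$ and period $2\pi/V$ in $\Theta_+$. Its mean $F_0(e_+)$ does not depend on $x$. For homogeneous $g$, $F-F_0=O(\eta)$ together with its derivatives. Moreover $\Theta_+=\omega(e_+)t+O(1)$ as a $C^{N+2}$ function of $e_+$. So $N+1$ integrations by parts show that $F-F_0$ contributes $O(\eta V^{-1}t^{-N-1})$ to the density. For other $g$, replace $\eta V^{-1}$ by $C_V$. The same argument applies with a smooth test function, and this proves (iv).

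Let $J_+$ be the action of the energy $e_+$ in the potential $U$, and put $g_+(J_+)=F_0(e_+)$. By Lemma \ref{char}(iv), $J(t,e)=J_++O(\eta V^{-1}t^{-N-1/2})$. Changing variables to $J_+$ in (\ref{xe}), we obtain
\[
\rho(t)=\rho^{ad}[g_+;W(t)]+O(\eta V^{-1}t^{-N-1/2}),
\]
with the same replacement for inhomogeneous $g$. This bounds the norm $|\cdot|_{0.8}$ in (iii).

For homogeneous $g$, Lemma \ref{char}(iv) also gives $|g_+-g|\lesssim\eta/V$. Integrating by parts in $J$, we get for $1\le t\le t'$
\begin{equation}\label{late}
\Big|\partial_x(\R_V-\R_\infty)\big|_t^{t'}\Big|\lesssim V^{-1}\big(\eta^2t^{-N}+\eta t^{-N-1/2}\big).
\end{equation}
Applying (\ref{early}) and (\ref{late}) to $\theta W$ and letting $\theta\to0$ gives the same bounds for the linear parts. Hence, for every $T\ge1$,
\begin{equation}\label{decay}
|\partial_x\N_V|_{1.5}\lesssim C_T\eta^2+\eta T^{-1/2},\qquad\lim_{V\to\infty}|\partial_x(\N_V-\N_\infty)|_{1.5}=0 ,
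\end{equation}
uniformly in $x$ and $W$.

\textit{Step 2. Regularity.} By (\ref{range}) and Step 1, it suffices to bound $[\partial_x\R_V]_n$ for large $n$ and $-30n\le t\le e^{2n/N}$. Write
\[
\R_V[W]=\int_0^1d\R_V[\theta W_{\le k_0}]W_{\le k_0}\,d\theta+\sum_{k>k_0}\int_0^1d\R_V[W_{\le k-1}+\theta\Delta_kW]\Delta_kW\,d\theta .
\]
Lemma \ref{line} verifies the hypotheses of Lemma \ref{atoms} for the terms with $k>k_0$. Step 1 of its proof verifies hypothesis 1) for the first term. Here $\jb t^C\lesssim e^{n/10}$, because $N$ is large. We decompose $\R_\infty$ and the linear parts in the same way.

Part (a) of Lemma \ref{line} gives (iii) and the first bound in (i). Part (b) gives
\[
[\partial_x\N_V]_n\lesssim\eta\big(R^{-1}+C_R(\eta^{1/2}+n^{-1/30})\big).
\]
Choose $R$ large, then a threshold for $n$, and then $\eta$ small. Below the threshold use (\ref{decay}). This proves (i).

For (ii), use part (c) where $m_n/\ell\le V^{1/2}$, part (a) elsewhere, and (\ref{decay}) for bounded $n$. We obtain
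\[
\sup_{n,\tau,x}\frac{[\partial_x(\N_V-\N_\infty)]_n}{1+m_n/\ell}\to0\qquad(V\to\infty).
\]
Now (ii) follows from Lemma \ref{ops}(iv) and (\ref{decay}).
\end{proof}

\section{Proof of Main Theorems}

The parameters are chosen in the order $r,w,a,\chi,\delta,H,V,\varepsilon$, where $\varepsilon=\|h\|$. In this section the constants in $\lesssim$ are independent of all of them unless we say otherwise. We write $o(1)$ for a quantity which is as small as we like once $\delta,H,V,\varepsilon$ are chosen in turn. Potentials are even in $x$. We write $\Phi=\Phi_1\cos x+\Phi_\perp$, and $\Pi_1\Phi=\Phi_1\cos x$.

By a dyadic partition, $\delta\mu_+(v)$ is a finite sum $\sum_jg_j(v/V_j)$, with $V_j=2^jw$ and with $g_j$ constant multiples of homogeneous profiles. The potential generated by the equilibrium in a given potential $\phi$ is then
\begin{equation}\label{total}
\R[\phi]=\frac1\delta\sum_jV_j\R_{V_j}\Big[g_j;\frac{\delta\phi}{V_j^2}\Big]-\chi\R_V[\nu;-\phi]-n_h\R_{HV}\Big[\nu;-\frac\phi{H^2}\Big].
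\end{equation}
Let $\gamma b\,\mathcal P$ be the linear part of $\phi-\R[\phi]$. On $\cos lx$ it has the symbol $1-l^{-2}Z(\lambda/l)$, where
\[
Z(\lambda)=\kappa_0Z_{\mu_0}(\gamma\lambda)+\kappa_0\gamma wZ_q\Big(\frac\lambda w\Big)+\chi Z_\nu\Big(\frac\lambda V\Big)+\frac{n_h}{H^2}Z_\nu\Big(\frac\lambda{HV}\Big).
\]
Here $q(v)=(\gamma w)^{-2}(\mu_0(\gamma wv)-\mu_0(0))(\vartheta(v)-1)$ is uniformly Gevrey. We compare $\mathcal P$ with the operators
\[
\mathcal D=\frac{1-l^{-2}Z_{\mu_0}(\gamma\partial_t/l)}{\gamma b}-\Pi_1,\qquad\mathcal L=\mathcal D+3A_0^2\Pi_1 .
\]
In either $X$ or $Y$, put
\[
\|\Phi\|_*=\|\Phi_1\|+\chi^{-1/2}\|\Phi_\perp\|,\qquad\tn F=\|(\partial_t+2)^{-1}F_1\|+\gamma\|F\|_* .
\]

\begin{lemma}\label{lin}
(i) In $X$ and in $Y$,
\begin{gather*}
\tn{\mathcal D\Phi}\lesssim\|\Phi\|_*,\qquad\tn{(\mathcal P-\mathcal D)\Phi}\lesssim(w+\chi+o(1))\|\Phi\|_*,\\
\tn{(\mathcal D-\partial_t+1)(u\cos x)}\lesssim\gamma\|u''\| .
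\end{gather*}

(ii) $\mathcal L$ has a causal inverse on $Y$, and $\|\mathcal L^{-1}F\|_*\lesssim\tn F$.

(iii) In $\re\lambda\ge\frac12$, the symbols of $\mathcal P$ have exactly one zero $\lambda_*$. It is simple and real, it belongs to $l=1$, and $|\lambda_*-1|\lesssim w+\chi+o(1)$.
\end{lemma}

\begin{proof}
The Fourier coefficients of a potential satisfy $\|l\Phi_l\|\lesssim\|\Phi\|$. So by Lemma \ref{ops}(iii), a multiplier $l^{-2}G_l(\partial_t/(\Lambda l))$ is bounded if the $G_l$ are bounded in $\mathcal S$. By (\ref{marg}) this applies to $(1-l^{-2}Z_{\mu_0})^{-1}-1$ for $l\ge2$. This gives (i) and (ii) on the modes $l\ge2$.

Let $D_0=1-Z_{\mu_0}$. Then $D_0(\lambda)=b\lambda+O(\lambda^2)$, and the functions
\[
\frac{D_0}{b\lambda},\qquad\frac{D_0-b\lambda}{b\lambda^2},\qquad G-b:=\frac b{D_0}-\frac1\lambda-b
\]
belong to $\mathcal S$. The first two give the first and third bounds in (i). Since $Z_\nu(0)=-c_1$, the symbol of $\gamma b(\mathcal P-\mathcal D)$ for $l=1$ is
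\[
(\kappa_0-1)D_0(\gamma\lambda)-\chi\big(Z_\nu(\lambda/V)-Z_\nu(0)\big)-\kappa_0\gamma wZ_q(\lambda/w)-n_hH^{-2}Z_\nu(\lambda/HV).
\]
The second term has norm $O(\chi)$, and norm $O(\chi/V)$ after composition with $(\partial_t+2)^{-1}$. This proves the second bound in (i).

Since $\gamma b/D_0(\gamma\lambda)=\lambda^{-1}+\gamma G(\gamma\lambda)$, the equation $\mathcal L(u\cos x)=F_1\cos x$ is equivalent to
\[
u=\mathcal GF_1+\gamma\big(1+\mathcal G(1-3A_0^2)\big)G(\gamma\partial_t)\big((1-3A_0^2)u+F_1\big).
\]
For small $\gamma$ a Neumann series solves this. Together with the identity $\mathcal G=(1+3\mathcal G(1-A_0^2))(\partial_t+2)^{-1}$, we get (ii).

For $l=1$, the symbol of $\mathcal D$ is $\lambda-1+O(\gamma)$ on bounded sets, and has size $\min\{|\lambda|,1/\gamma\}$ for large $|\lambda|$. That of $\mathcal P-\mathcal D$ is $O(w+\chi+o(1))\min\{|\lambda|,1/\gamma\}$. For $l\ge2$, the symbol of $\gamma b\mathcal P$ is bounded away from zero. So (iii) follows from Rouch\'e's theorem and conjugation symmetry.
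\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Lemma \ref{lin}(iii). We may assume that $\lambda_*>0.95$. Fix a Gevrey function $\zeta(t)$ which is $0$ for $t\le\frac14$ and $1$ for $t\ge\frac34$.

\textit{Step 1. The initial data as a source.} In this step constants may depend on $K$, $\kappa$ and the equilibrium. Let $(f^{tr},\phi^{tr})$ be the global classical solution with data $\mu+h$. We use the standard local Gevrey theory (\cite[Section 2]{bmm}, \cite{vr}), whose energy estimate is the same for two species. It states that data in a bounded Gevrey set, with a fixed compact support, have solutions which are bounded in the Gevrey class on a common interval $[0,t_*]$. By the equation they are then Gevrey in $t$ as well.

Put $\phi=\zeta(t/t_*)\phi^{tr}$. Solve the Vlasov equations with the potential $\phi$ backward from $f^{tr}(t_*)$, and call the result at time zero $\mu+\tilde h$. Then $\tilde h$ is symmetric and $O(\varepsilon)$. Its components vanish for $|v|\le w/2$ and $|v|\le V/2$ respectively. Let $\mathcal H_h[\phi]$ denote the potential generated by data $h$ transported in $\phi$. Define the source $\Sigma$ by
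\begin{equation}\label{source}
\phi=\R[\phi]+\mathcal H_{\tilde h}[\phi]-\mathcal H_{\tilde h}[0]+\Sigma .
\end{equation}
Then $\Sigma=0$ for $t\le t_*/4$, and $\Sigma=\mathcal H_{\tilde h}[0]$ for $t\ge3t_*/4$. Interpolate between the $O(\varepsilon)$ bounds and the Gevrey bounds. We find that $\tilde h$ has Gevrey norm $O(\varepsilon^{0.99})$, and that
\[
|\partial_t^j\Sigma_x|\lesssim\varepsilon^{0.99}R^jj!^{s_0}\exp(-c|t|^{1/s_0}).
\]

For given $\tilde h$ and $\Sigma$, (\ref{source}) is a VP system with smooth data and a given external field. By Gronwall's inequality it has only one solution which vanishes for $t\le0$ and has a locally bounded density. So it suffices to construct such a solution with the required behavior.

Let $\phi^0=\phi^{tr}1_{[0,t_*]}$. The pairs $(h,\phi^0)$ and $(\tilde h,\zeta(t/t_*)\phi^0)$ produce the same distributions for $t\ge t_*$. Linearizing this fact, and the two Poisson equations on $[0,t_*]$, gives
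\[
\Sigma-1_{t>0}\mathcal H_h[0]=\gamma b\,\mathcal P\big((\zeta(t/t_*)-1)\phi^0\big)+O(\varepsilon^2)
\]
uniformly in $t$. The symbol of $\mathcal P$ vanishes at $\lambda_*$ for $l=1$. So the Laplace transform of $\Sigma_1$ at $\lambda_*$ is $\pi^{-1}\mathfrak p(h)+O(\varepsilon^2)$.

Let $\Sigma'=\Sigma/(\gamma ba)$, and let $\Phi^{lin}$ be the solution of $\mathcal P\Phi^{lin}=\Sigma'$ which vanishes for $t\le0$. Shifting the Laplace contour to $\re\lambda=\frac12$, we get
\[
\big|\partial_t^j\partial_x\big(\Phi^{lin}-C_he^{\lambda_*t}\cos x\big)\big|\lesssim\varepsilon^{0.99}R^jj!^{s_0}e^{t/2}\qquad(t\in\mathbf R).
\]
Here $|C_h|\approx\varepsilon$ by (\ref{cone}). Translating $x$ by $\pi$ if necessary, assume $C_h>0$. Define $T_0$ by $C_he^{\lambda_*T_0}=1$, and \emph{move the origin of time to $T_0$}. Put
\[
\Psi=(1-\zeta)\Phi^{lin},\qquad\Psi_0=(1-\zeta)e^t\cos x,\qquad\Xi_0=A_0\cos x-\Psi_0\in Y .
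\]
Since $e^{T_0}\lesssim\varepsilon^{-1/0.95}$, we have $\varepsilon^{0.99}e^{0.9T_0}\to0$. So Lemma \ref{ops}(ii) gives
\begin{equation}\label{psi}
\|\Sigma'\|_X=o(1),\qquad\|\Psi-\Psi_0\|_{*,X}\le C|\lambda_*-1|+o(1),
\end{equation}
with $C$ independent of the parameters.

In the new time, the incoming profile of $\tilde h$ is $\tilde h(x-vT_0,v)$. Split it dyadically in $v$. Since $T_0^j\le100^jj!\,e^{T_0/100}$, each piece is $O(\varepsilon^{0.9})$ times a profile satisfying (\ref{gclass}). Suppose that $\phi$ vanishes for $t\le-T_0$ and that $\|\phi\|_X\le\eta_0/4$. Then $\mathcal H_{\tilde h}[\phi]-\mathcal H_{\tilde h}[0]$ also vanishes for $t\le-T_0$, and Proposition \ref{key}(iii) gives
\begin{equation}\label{hterm}
\|\mathcal H_{\tilde h}[\phi]-\mathcal H_{\tilde h}[0]\|_Y\lesssim\varepsilon^{0.9}e^{0.7T_0}=o(1).
\end{equation}

\textit{Step 2. The fixed point.} We look for $\phi=a\Phi$, $\Phi=\Psi+\Xi$, with $\Xi$ in the set
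\[
\mathcal K=\{\Xi\text{ real and even}:\ \Xi=0\text{ for }t\le-T_0,\ \|\Xi-\Xi_0\|_{*,Y}\le r\}.
\]
This set is convex, and compact for uniform convergence. For small $\varepsilon$ it contains $\zeta(t+T_0)\Xi_0$, because $\Xi_0=O(e^{3t})$ at $-\infty$. On $\mathcal K$ we have $\|\Phi\|_{*,X}\lesssim1$. So Proposition \ref{key} applies to every term once $a$ is small in terms of $w$, and $\delta$ is small.

Divide (\ref{source}) by $\gamma ba$. It becomes
\[
\mathcal E(\Phi):=\mathcal P\Phi-\Sigma'+\mathcal Q(\Phi)=0,
\]
where $\mathcal Q$ collects the nonlinear terms. Define $\mathcal T\Xi=\Xi-\mathcal L^{-1}\mathcal E(\Psi+\Xi)$. By causality, $\mathcal T\Xi$ vanishes for $t\le-T_0$. Since $(\partial_t-1)A_0=-A_0^3$, we have $\mathcal T\Xi-\Xi_0=-\mathcal L^{-1}(F^1+F^2+F^3)$, where
\begin{align*}
F^1&=\mathcal P\Psi-\Sigma'-(\partial_t-1)\Psi_0,\\
F^2&=(\mathcal P-\mathcal D)\Xi+(\mathcal D-\partial_t+1)\Xi_0,\\
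F^3&=\mathcal Q(\Phi)-A_0^3\cos x-3A_0^2\Pi_1(\Xi-\Xi_0).
\end{align*}
The function $F^1$ vanishes for $t\le0$, so its norms in $X$ and $Y$ agree. Also
\[
F^1=(\mathcal P-\mathcal D)\Psi+\mathcal D(\Psi-\Psi_0)+(\mathcal D-\partial_t+1)\Psi_0-\Sigma'.
\]
So Lemma \ref{lin} and (\ref{psi}) give $\tn{F^1}_Y+\tn{F^2}_Y\lesssim w+\chi+o(1)$.

We turn to $F^3$. By Proposition \ref{key}(i), the nonlinear part of the ion term in (\ref{total}) tends to zero as $\delta\to0$. That of the hot electrons is $O(n_hH^{-2})$, uniformly in $V$. With (\ref{hterm}) and the definition of $\gamma$, we get
\[
\mathcal Q(\Phi)=\frac4{c_3a^3}\N_V[\nu;-a\Phi]+o(1)\quad\text{in }Y .
\]
By Proposition \ref{key}(i)--(ii), replacing $\N_V$ by $\N_\infty$ costs at most
\[
C_w\gamma\chi^{-1/2}a^{-2}+o(1)\le C_w\chi^{1/2}+o(1)
\]
in the norm $\tn\cdot$.

Now use (\ref{cubic}). The coefficient of $\cos x$ in $\cos^3x-\jb{\cos^2x}_x\cos x$ is $\frac14$, and $\|\Phi_\perp\|_X\lesssim\chi^{1/2}$. So the first mode of $4c_3^{-1}a^{-3}\N_\infty[\nu;-a\Phi]$ is $\Phi_1^3+O(a+\chi^{1/2}/a)$ in $Y$. The other modes are $O(1/a)$, and contribute $O(\chi^{1/2})$ to $\tn\cdot$. Finally, Lemma \ref{ops}(i) and (\ref{psi}) give
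\[
\|\Phi_1^3-A_0^3-3A_0^2(\Xi-\Xi_0)_1\|_Y\lesssim r^2+w+\chi+o(1).
\]
Altogether,
\[
\|\mathcal T\Xi-\Xi_0\|_{*,Y}\le C(r^2+w+a)+C_{w,a}\chi^{1/2}+o(1).
\]
We may assume that $r$ is small. Choosing the parameters in the stated order makes the right side at most $r$. Thus $\mathcal T$ maps $\mathcal K$ into itself.

If $\Xi^n\to\Xi$ uniformly in $\mathcal K$, then by interpolation the potentials and their time derivatives converge with slightly weaker weights. So the characteristics converge, and $\mathcal T\Xi^n\to\mathcal T\Xi$ pointwise. By compactness the convergence is uniform. The Schauder theorem gives a fixed point, and this is a solution of (\ref{source}).

\textit{Step 3. Conclusion.} By Step 1, $a\Phi$ coincides with $\phi^{tr}$ after the initial interval of length $t_*$. On that interval both are $O(\varepsilon)$. We have $\|\Phi-A_0\cos x\|_X\lesssim r$. After decreasing $r$ by a constant factor, this gives both estimates of the theorem, with $U=a\Phi(\infty,\cdot)$. By Proposition \ref{key}(iv), $f_\pm$ converge weakly to functions $f^\infty_\pm$ of the energies, which are even in $v$ by symmetry. The densities converge uniformly, so $-U''=\int(f_+^\infty-f_-^\infty)dv$. The first Fourier coefficient of $U$ is not zero. Hence the limit is a BGK wave of minimal period $2\pi$.
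\end{proof}

\begin{proof}[Proof of Theorem \ref{het}]
Repeat Steps 2 and 3 with $\tilde h=0$, $\Sigma=0$ and $\Phi^{lin}=e^{\lambda_*t}\cos x$. Omit the condition for $t\le-T_0$ in the definition of $\mathcal K$. The fixed point solves $\phi=\R[\phi]$ for all $t$, and so gives a solution of (\ref{vp}). As $t\to-\infty$, $|\phi|+|\phi_t|=O(e^{0.85t})$. So the characteristics give $\|f_\pm(t)-\mu_\pm\|_\infty=O(e^{0.8t})$.
\end{proof}

\section{Examples}

1. Let $\mu_0(v)=c\,v^2e^{-v^2/2}\big(1-\zeta(|v|-R)\big)$, where $\zeta$ is the cutoff of Section 5, taken nondecreasing with $\zeta<1$ on $t<\frac34$. Choose $c$ so that $Z_{\mu_0}(0)=\int\mu_0/v^2=1$. We check (\ref{marg}) for large $R$. Clearly $b=2\pi c>0$. The equation $Z_{\mu_0}(\lambda)=l^2$ implies
\[
l^2(\lambda^2+2)+\int\mu_0=\int\frac{v\mu_0'(v)(2-v^2)}{\lambda^2+v^2}\,dv ,
\]
and the numerator on the right is nonnegative. If $\lambda^2$ is not real, the two sides have imaginary parts of opposite signs. For $\lambda>0$ the left side increases and the right side decreases, and at $\lambda=0$ they equal $2l^2+\int\mu_0$ and $2+\int\mu_0$. So there is no root with $\re\lambda>0$.

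For $\lambda=i\sigma\ne0$, $Z_{\mu_0}$ is real only if $\mu_0'(\sigma)=0$. At $|\sigma|=\sqrt2$ it equals $\int v\mu_0'/(v^2-2)<0$. For $|\sigma|\ge R+\frac34$ it equals $\int\mu_0/(v+\sigma)^2$, which is less than $1$ when $R$ is large. This proves (\ref{marg}). In this example the ions are two beams separated by an empty gap.

2. For this equilibrium, consider the data commonly used in simulations,
\[
f_+(0)=(1+\varepsilon\cos x)\mu_+(v),\qquad f_-(0)=\mu_-(v).
\]
The perturbation belongs to $\mathcal V_K$ for large $K$, and
\[
\mathfrak p(h)=\varepsilon\pi\int\frac{\lambda_*\mu_+(v)}{\lambda_*^2+v^2}\,dv\ne0 .
\]
So for every sufficiently small $\varepsilon\ne0$ the solution converges to a BGK wave, with $\|U\mp a\cos x\|_{C^1}\le ra$.

3. Solutions with $f_\pm(t,-x,-v)=f_\pm(t,x,v)$ are the solutions on $[0,\pi]$ with specular reflection and zero field at the two walls. For that boundary value problem the symmetry in Theorem \ref{main} is no restriction. On the circle it removes the translation and Galilean modes of the final wave. Treating general perturbations would require a modulation argument, which we have not carried out.

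\begin{thebibliography}{99}
\bibitem{am} T. Armstrong and D. Montgomery, Asymptotic state of the two-stream instability, J. Plasma Phys. 1 (1967), 425--433.
\bibitem{ar} V. I. Arnold, Mathematical Methods of Classical Mechanics, Springer, 1989.
\bibitem{beh} A. Baradat, L. Ertzbischoff and D. Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.
\bibitem{bmm} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016), Art. 4.
\bibitem{bgk} I. B. Bernstein, J. M. Greene and M. D. Kruskal, Exact nonlinear plasma oscillations, Phys. Rev. 108 (1957), 546--550.
\bibitem{bghp} D. Bian, E. Grenier, W. Huang and B. Pausader, Stability and instability of small BGK waves, arXiv:2601.10030.
\bibitem{cl} S. Chaturvedi and J. Luk, Linear and nonlinear phase mixing for the gravitational Vlasov-Poisson system under an external Kepler potential, arXiv:2409.14626.
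\bibitem{ck} C. Z. Cheng and G. Knorr, The integration of the Vlasov equation in configuration space, J. Comput. Phys. 22 (1976), 330--351.
\bibitem{cr} J. D. Crawford, Amplitude equations for electrostatic waves: universal singular behavior in the limit of weak instability, Phys. Plasmas 2 (1995), 97--128.
\bibitem{cj} J. D. Crawford and A. Jayaraman, Nonlinear saturation of an electrostatic wave: mobile ions modify trapping scaling, Phys. Rev. Lett. 77 (1996), 3549--3552.
\bibitem{de} B. Despr\'es, Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states, Ann. Henri Poincar\'e 20 (2019), 2767--2818.
\bibitem{dy} E. M. Dyn'kin, The pseudoanalytic extension, J. Anal. Math. 60 (1993), 45--70.
\bibitem{frs} E. Faou, F. Rousset and T. Seetohul, Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model, arXiv:2609.16998.
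\bibitem{gl} Y. Guo and Z. Lin, The existence of stable BGK waves, Comm. Math. Phys. 352 (2017), 1121--1152.
\bibitem{gs} Y. Guo and W. Strauss, Nonlinear instability of double-humped equilibria, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995), 339--352.
\bibitem{hm} M. Had\v zi\'c and M. Moreno, On absence of embedded eigenvalues and stability of BGK waves, arXiv:2412.07025.
\bibitem{mv} C. Mouhot and C. Villani, On Landau damping, Acta Math. 207 (2011), 29--201.
\bibitem{rb} K. V. Roberts and H. L. Berk, Nonlinear evolution of a two-stream instability, Phys. Rev. Lett. 19 (1967), 297--300.
\bibitem{sr} A. Simon and M. N. Rosenbluth, Single-mode saturation of the bump-on-tail instability: immobile ions, Phys. Fluids 19 (1976), 1567--1580.
\bibitem{vr} R. Velozo Ruiz, Gevrey regularity for the Vlasov-Poisson system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021), 1145--1165.
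\bibitem{we} R. Weder, Asymptotic stability of Bernstein-Greene-Kruskal (BGK) waves, Landau damping, and scattering theory, arXiv:2606.16194.
\end{thebibliography}

\end{document}
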